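\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\title[The tautological ring of a very general Jacobian]{Cup products of Johnson classes and the tautological ring of a very general Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem \ref{mainJ}}
\newtheorem*{thmB}{Theorem \ref{polish}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ag}{\mathfrak{a}_g}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\begin{abstract}
Modulo algebraic equivalence, the tautological ring of a Jacobian is generated by classes $p_1,p_2,\ldots$, which give Johnson's higher invariants in families. For a very general curve of genus $g$ we determine exactly where the relations among them begin: the monomials of codimension $k$ and Beauville weight $j$ are linearly independent if and only if $k+j\le g$. This proves Polishchuk's conjecture on the relations in every weight $j\le (g+1)/3$, and in full for $g\le 7$.
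\end{abstract}

\maketitle

\section{Introduction}
Let $C$ be a smooth projective complex curve of genus $g\ge2$, let $J$ be its Jacobian, and let $\mathrm{A}(J)$ be the ring of cycles on $J$ with rational coefficients modulo algebraic equivalence. Write $p_a\in \mathrm{A}^a(J)$ for the component of codimension $a$ of the Fourier transform of $[C]$. Beauville \cite{be} showed that the image of
\[\varphi:R:=\Q[x_1,x_2,\ldots]\longrightarrow \mathrm{A}(J),\qquad x_a\longmapsto p_a,\]
is the smallest subring which contains $[C]$ and is stable under the natural operations on $\mathrm{A}(J)$. It is called the \emph{tautological ring}. We give $x_a$ codimension $a$ and weight $a-1$, and denote by $R^k_{(j)}$ the span of the monomials of codimension $k$ and weight $j$. Classes of positive weight are homologically trivial.

Many relations are known. Colombo-van Geemen \cite{cvg} proved that $p_a=0$ if $C$ has gonality at most $a$, and Herbaut \cite{he} obtained relations from linear series of higher dimension. Polishchuk \cite{po} constructed an ideal $\ag\subset\Ker\varphi$ depending only on $g$, and conjectured that $\Ker\varphi=\ag$ for a very general curve. Moonen \cite{mo} analyzed the ring $R/\ag$.

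It has been much harder to show that an element is \emph{not} a relation. For a very general curve, Ceresa \cite{ce} proved $p_2\ne0$ for $g\ge3$, and Fakhruddin \cite{fa} proved $p_3\neq0$ for $g\ge11$. Building on Ikeda's work \cite{ik}, Voisin \cite{vo} proved $p_{s+1}\ne0$ for $g>s(s+3)/2$. These statements concern one generator at a time, whereas Polishchuk's conjecture is about linear combinations of products. We prove the following.

\begin{thmA}
Let $C$ be very general and $0\le j<k$. Then $\varphi$ is injective on $R^k_{(j)}$ if and only if $k+j\le g$.
\end{thmA}

\begin{thmB}
Let $C$ be very general and $0\le j\le k\le g$. Put $m=k-j$ and $b=g-k$. If $j\le\max(m,b)$, then $\Ker\varphi$ and $\ag$ agree in $R^k_{(j)}$, and $\dim\varphi(R^k_{(j)})$ is the number of partitions of $j$ contained in an $m\times b$ rectangle. In particular, Polishchuk's conjecture holds in every weight $j\le(g+1)/3$.
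\end{thmB}

\noindent
For example, there are no relations at all in codimension $k\le(g+1)/2$. The case $j=k-1$ of Theorem \ref{mainJ}, where there is a single monomial, is \cite[Conjecture 0.4]{vo}. We treat $g\le8$ in Section \ref{sec:low}. We do not prove Polishchuk's conjecture in general: the first case left open is $(g,k,j)=(8,6,4)$.

Our argument resembles Sakasai's computation \cite{sa} of cup products of second Johnson classes, which follows a method of Hain \cite{ha}. There the kernel of a cup product map is trapped between two bounds. Relations come from a Lie algebra, and the other products are detected on abelian cycles, built from commuting twists along disjoint curves. The map $\varphi$ is of the same kind. Over the Torelli space, the cohomology class of $p_{s+1}$ is, up to sign, Johnson's invariant $\tau_s$ (see Church-Farb \cite{cf}), so $\varphi$ forms cup products of Johnson classes.

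Our lower bound of the kernel comes from an action of $\mathfrak{sl}_2$. For the upper bound, abelian cycles cannot be used as they stand, because algebraically trivial cycles need not vanish on them. We also test a product on disjoint pieces, but the pieces are clusters of points on $C$. For a product of $m$ classes we mark $m$ points and split off the cluster around each marked point in turn (Section \ref{sec:prod}). This is made possible by a vanishing theorem for configuration spaces over an arbitrary \'etale cover of the moduli stack (Section \ref{sec:conf}).

The use of the Hodge filtration and complex conjugation to prove such a theorem, and its application to algebraic equivalence, are due to Nori \cite{no}. Computing one cohomology group through the two projections of a product of curves is a device from the theory of syzygies \cite{vo2,el}. The decomposition by diagonals is suggested by Looijenga's stable computation \cite{lo}, and our cubes by the theory of FI-modules \cite{cef}.

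\section{Preliminaries}
\subsection{Tautological classes and Polishchuk's ideal}\label{subsec:taut}
Fix $o\in C$, and let $\iota:C\to J$ be the Abel-Jacobi map based at $o$. Let $\ell$ be the class of the Poincar\'e bundle on $J\times J$, normalized by
$(\iota\times\iota)^*\ell=\Delta-o\times C-C\times o$. Then
\[p_a=\frac1{(a+1)!}\,\pr_{2*}\bigl((\iota\times1)^*\ell^{a+1}\bigr).\]
Multiplication by $n$ pulls $p_a$ back to $n^{a+1}p_a$, so $\Ker\varphi$ is bigraded. A monomial in $R^k_{(j)}$ has $m=k-j$ factors. We put $b=g-k$, so that $g=m+b+j$, and the inequality $k+j\le g$ reads $j\le b$.

Polishchuk \cite{po} proved that $\Ker\varphi$ is stable under
\[\cD=-g\frac{\partial}{\partial x_1}+\frac12\sum_{a,c\ge1}\binom{a+c}{a}x_{a+c-1}\frac{\partial^2}{\partial x_a\partial x_c}\]
(see also \cite[Section 2]{mo}). The ideal $\ag$ is the smallest $\cD$-stable ideal containing all monomials of codimension greater than $g$. The commutator $[x_1,-\cD]$ acts on $R^k_{(j)}$ as the scalar $k+m-g=m-b$. Thus $x_1$ and $-\cD$ generate an action of $\mathfrak{sl}_2$ which preserves $j$. The spaces $R/\ag$, $\Ker\varphi/\ag$ and $\varphi(R)$ are finite dimensional $\mathfrak{sl}_2$-modules. Hence the dimensions of their bigraded pieces are symmetric in $m$ and $b$.

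\subsection{Families of curves}\label{subsec:fam}
We call $C$ \emph{very general} if its moduli point lies on no proper subvariety of $M_g$ defined over $\overline{\Q}$.

Throughout, $S$ is a smooth connected affine complex variety, and $\cC\to S$ is a smooth projective family of curves of genus $g$ with a section $o$. We assume that its Kodaira-Spencer map is an isomorphism, that is, $S$ is \'etale over the moduli stack. Products of $S$-schemes are taken over $S$. We write $\omega$ and $T$ for the relative cotangent and tangent bundles of $\cC$.

For a finite set $A$, put $X_A=\cC^A$. For $\emptyset\ne I\subset A$, let $\Delta_I\subset X_A$ be the locus where the points indexed by $I$ coincide. For a partition $\rho$, put $\Delta_\rho=\bigcap_{I\in\rho}\Delta_I$. Let $U_A\subset X_A$ be the open set where all the points are distinct.

\subsection{Cubes}
Let $(K_A)_{A\subset E}$ be a commutative cube of complexes, with maps $K_{A'}\to K_A$ for $A'\subset A$. We write $\Tot K_A$ for the total complex in which $K_A$ lies in column $|A|-|E|$. It is an iterated mapping cone. Derived direct images in a cube are formed with functorial resolutions.

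\section{Description of the logarithmic forms}
Let $\cT_A$ be the sheaf of vector fields on $X_A$ tangent to all $\Delta_{\{i,i'\}}$, and let $\cE_A$ be its dual, the sheaf of logarithmic $1$-forms in the sense of K.~Saito \cite{ks}. Let $q:X_A\times\cC\to X_A$ be the projection, and let $D_A\subset X_A\times\cC$ be the sum of the tautological sections.

\begin{lem}\label{log}
The sheaf $\cT_A$ is locally free, and $\cE_A\cong q_*\bigl(\omega^{2}(D_A)\bigr)$. For $A'\subset A$, the pull-back of forms corresponds to the inclusion $\omega^2(D_{A'})\subset\omega^2(D_A)$.
\end{lem}

\begin{proof}
Near a point of $X_A$, group the indices into clusters of coinciding points. Choose a fiber coordinate $z$ for each cluster, and let $z_i$ be its value at the $i$-th point. A vector field with $z_i$-components $\xi_i$ lies in $\cT_A$ exactly when $z_i-z_{i'}$ divides $\xi_i-\xi_{i'}$ within each cluster. Equivalently, for each cluster the Lagrange polynomial $P(z)$ with $P(z_i)=\xi_i$ has holomorphic coefficients. Indeed, divisibility excludes poles at a general point of each diagonal, hence everywhere. This gives an exact sequence of vector bundles
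\[0\to q_*(T|_{D_A})\to\cT_A\to T_S\otimes\cO_{X_A}\to0 .\]
It also shows that a field in $\cT_A$ lifts locally to a field on $X_A\times\cC$ tangent to $D_A$: near a cluster, add the component $P(z)\partial_z$. Two such lifts differ by a section of $T(-D_A)$. We obtain a Kodaira-Spencer map $\cT_A\to R^1q_*T(-D_A)$, which maps the sequence above to
\[0\to q_*(T|_{D_A})\to R^1q_*T(-D_A)\to R^1q_*T\to0 .\]
It is the identity up to sign on the left, and an isomorphism on the right by our assumption on $S$. So it is an isomorphism, and we apply Serre duality. Over $U_A$ this is the usual description of the cotangent bundle of the moduli of pointed curves, which is compatible with forgetting points. The last assertion follows since the sheaves are torsion free.
\end{proof}

We need to allow further factors. Let $Y_1,\ldots,Y_e\to S$ be arbitrary smooth projective families of connected curves. For $B\subset[e]:=\{1,\ldots,e\}$, put $Y_B=\prod_{l\in B}Y_l$. Define $\cT_{A,B}$ and $\cE_{A,B}$ on $X_A\times Y_B$ by the same tangency condition, which involves only the indices in $A$. Omitting pull-backs, we have
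\begin{equation}\label{eq:ext}
0\to\cE_A\to\cE_{A,B}\to\bigoplus_{l\in B}\omega_{Y_l/S}\to0 .
\end{equation}

Let $\widetilde X_A\to X_A$ be the relative Fulton-MacPherson space \cite{fm}, the blow-up of the product of the ideals of all $\Delta_I$ with $|I|\ge2$. It is smooth, the complement of $U_A$ is a normal crossing divisor, and the projections $U_A\to U_{A'}$ extend. Let $\beta:\widetilde X_A\times Y_B\to X_A\times Y_B$ be the induced map, and let $\Omega^\bullet(\log)$ be the usual logarithmic de Rham complex on its source. We regard $\cL^t_{A,B}:=\beta^*\wedge^t\cE_{A,B}$ as a sheaf of $t$-forms with poles along the boundary.

\begin{lem}\label{compare}
The sheaves $\cL^\bullet_{A,B}$ are closed under $d$ and contain $\Omega^\bullet(\log)$. Moreover $R\beta_*\cL^t_{A,B}=\wedge^t\cE_{A,B}$.
\end{lem}

\begin{proof}
The local flow of a field in $\cT_{A,B}$ preserves each $\Delta_I$. So it lifts to the blow-up and preserves the boundary. Thus these fields lift to logarithmic vector fields. A $t$-form belongs to $\cL^t_{A,B}$ exactly when its values on the lifted fields are regular, which gives the inclusion. Since $\cT_{A,B}$ is closed under brackets, Cartan's formula gives closure under $d$. The last assertion follows from $R\beta_*\cO=\cO$.
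\end{proof}

\section{Computation for the case of configuration spaces}\label{sec:conf}
\subsection{Statement for $U_A$}
For $r\ge1$, the pull-back maps form a cube, and we put
\[P_r(Y_1,\ldots,Y_e):=\Tot_{A\subset[r],\,B\subset[e]}R\Gamma(U_A\times Y_B,\C).\]

\begin{thm}\label{mainU}
If $i<2r$ and $i\le g+e$, then $H^i\bigl(P_r(Y_1,\ldots,Y_e)\bigr)=0$.
\end{thm}

\noindent
The inequality $i<2r$ is the one in Nori's theorem. The gain of one degree for each curve $Y_l$ in the second inequality is what will allow us to treat products.

\subsection{Vanishing of coherent cohomology}
\begin{lem}\label{count}
The locus $W\subset\cC^t$ where $h^0(y_1+\cdots+y_t)\ge2$ has codimension at least $g-t+1$.
\end{lem}

\begin{proof}
A divisor in $W$ contains the polar divisor of a function $f$ of some degree $1\le d\le t$. The pair $(C,f)$ is determined up to finitely many choices by its branch points, of which there are at most $2g+2d-2$. The two-parameter family of functions $cf+c'$, $c\neq0$, has a single polar divisor. Therefore
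\[\dim W\le\max_d\,\bigl(2g+2d-4+(t-d)\bigr)\le2g+2t-4,\]
while $\dim\cC^t=3g-3+t$.
\end{proof}

Write $\pi$ for the structure map of any $S$-scheme.

\begin{lem}\label{coh}
The cohomology sheaves of
\[\Tot_{A\subset[r],\,B\subset[e]}R\pi_*\wedge^t\cE_{A,B}\]
vanish in degrees less than $\min(r,\,g+e-t+1)$.
\end{lem}

\begin{proof}
First let $e=0$. Since $\wedge^t\cE_A$ is a natural direct summand of $\cE_A^{\otimes t}$, we may work with the latter. On $X_A\times\cC^t$, with points $(z_i)$ and $(y_u)$, consider the line bundle
\[L_A=(\omega^2)^{\boxtimes t}\otimes\cO\Bigl(\sum_{i\in A}\sum_{u=1}^t\{z_i=y_u\}\Bigr),\]
where the first factor comes from $\cC^t$. On each fiber $H^1(\omega^2(D_A))=0$. By Lemma \ref{log} and the K\"unneth formula, the derived direct image of $L_A$ on $X_A$ is $\cE_A^{\otimes t}$.

Now push forward to $\cC^t$ instead. Let $D$ be the universal divisor on $\cC\times\cC^t$, and resolve $\cO(D)$ by
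\[\cO(D+2g\,o)\longrightarrow\cO(D+2g\,o)|_{2g\,o}.\]
Both terms are acyclic for the projection to $\cC^t$. Their direct images form a complex of vector bundles $G=[G^0\to G^1]$, and the constant function $1$ spans a line subbundle of $G^0$ killed by the differential. Using this resolution in each variable $z_i$, we identify the direct image of $L_A$ with $(\omega^2)^{\boxtimes t}\otimes G^{\otimes A}$. The maps of the cube insert $1$ in the new factors. Hence
\[\Tot_{A\subset[r]}R\pi_*\cE_A^{\otimes t}\simeq R\pi_*\bigl((\omega^2)^{\boxtimes t}\otimes\overline G^{\,\otimes r}\bigr),\qquad \overline G=[G^0/\cO\to G^1].\]

Outside $W$, the differential of $\overline G$ is injective on every fiber. So there $\overline G^{\,\otimes r}$ is quasi-isomorphic to a vector bundle in degree $r$. On the other hand, $\overline G^{\,\otimes r}$ is a complex of vector bundles in nonnegative degrees on a smooth variety. By Lemma \ref{count}, its local cohomology along $W$ vanishes in degrees less than $g-t+1$. The local cohomology triangle shows that its cohomology sheaves vanish in degrees less than $\min(r,g-t+1)$. The same then holds for the direct image. This proves the case $e=0$.

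Denote the complex for $e=0$ by $\mathcal P^t$. For general $e$, filter $\wedge^t\cE_{A,B}$ by means of \eqref{eq:ext}. The graded pieces of the total complex are sums, over subsets $B'\subset[e]$, of
\[\mathcal P^{t-|B'|}\otimes\bigotimes_{l\in B'}R\pi_*\omega_{Y_l/S}\otimes\bigotimes_{l\notin B'}\bigl(R^1\pi_*\cO_{Y_l}\bigr)[-1].\]
Here we used that the cone of $\cO_S\to R\pi_*\cO_{Y_l}$ is $R^1\pi_*\cO_{Y_l}[-1]$. All factors after the first have locally free cohomology sheaves. So this piece vanishes in degrees less than
\[e-|B'|+\min(r,\,g-t+|B'|+1)\ \ge\ \min(r,\,g+e-t+1).\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{mainU}}
Write $P=P_r(Y_1,\ldots,Y_e)$. It comes from a diagram of smooth varieties, so $H^i(P)$ carries a mixed Hodge structure \cite{de}. Recall that $H^n$ of a smooth variety has weights at least $n$. The exact sequences of the iterated cone then show that $H^i(P)$ has weights at least $i$.

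Put $p=i-r+1$. We claim that $F^pH^i(P)=0$. The varieties $\widetilde X_A\times Y_B$ can be completed, compatibly with the projections, to smooth projective varieties in which $U_A\times Y_B$ has normal crossing boundary. For this, proceed by induction on $(A,B)$, take closures in products, and resolve outside the given open sets. It follows that $F^pH^i(P)$ lies in the image of
\[H^i\Tot R\Gamma\bigl(\widetilde X_A\times Y_B,\,\Omega^{\ge p}(\log)\bigr).\]
By Lemma \ref{compare}, the map from this group to $H^i(P)$ factors through
\[H^i\Tot R\Gamma\bigl(\widetilde X_A\times Y_B,\,\cL^{\ge p}_{A,B}\bigr).\]
The last group has a filtration whose graded pieces are subquotients of
\[H^{i-t}\Tot R\Gamma\bigl(X_A\times Y_B,\,\wedge^t\cE_{A,B}\bigr),\qquad t\ge p.\]
Here $i-t<r$ and $i-t<g+e-t+1$. So these groups vanish by Lemma \ref{coh}, which proves the claim.

By the claim and Hodge symmetry, every Hodge type $(u,v)$ occurring in $H^i(P)$ has $u,v\le i-r$. Then $u+v\le2i-2r<i$, which is excluded by the bound on weights. Hence $H^i(P)=0$. \qed

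\section{Computation for the case of a product of curves}\label{sec:prod}
\subsection{Statement for $X_N$}
Let $N$ be a finite set. We add one more index $*$, to which we attach a smooth projective family of connected curves $Y_*\to S$ with a section. In the application, $Y_*$ parametrizes an algebraic equivalence. For $A\subset N$ we write $A*=A\cup\{*\}$ and $X_{A*}=X_A\times Y_*$.

For $A\subset N*$, let $\Lambda(A)$ be the complex of compactly supported smooth complex forms on $X_A$. Let $M(A)^i$ be the linear dual of the space of such forms of degree $\dim_{\mathbb R}X_A-i$. By Poincar\'e duality,
\[H^i(M(A))=H^i(X_A;\C).\]
Let $I\subset A$ be a nonempty subset of $N$, or $I=\{*\}$. Define $\partial_I:\Lambda(A)\to\Lambda(A\setminus I)$ by restricting to $\Delta_I$ and integrating over the common point. Its transpose
\[\delta_I:M(A\setminus I)\longrightarrow M(A)\]
has degree $2|I|-2$ and induces $x\mapsto x\times[\Delta_I]$ in cohomology. For a singleton, this is the pull-back along a projection. By Fubini's theorem, the operators of disjoint sets commute on the level of complexes.

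For $G\subset N$, let $\cF(G)$ consist of all nonempty subsets of $G$ and all singletons of $N*$. Define the Koszul complex
\[K(A;G)=\bigoplus_\nu M\Bigl(A\setminus\bigcup_{I\in\nu}I\Bigr)\otimes\bigwedge_{I\in\nu}\epsilon_I .\]
Here $\nu$ runs over the sets of pairwise disjoint members of $\cF(G)$ contained in $A$. The symbol $\epsilon_I$ has degree $2|I|-3$, and the differential sends it to the operator $\delta_I$. The summand $\nu=\emptyset$ gives a map
\begin{equation}\label{eq:toK}
H^*(X_A;\C)\longrightarrow H^*(K(A;G)),
\end{equation}
which kills $x\times[\Delta_I]$ for every $I\in\cF(G)$. Every $\delta_I$ also defines a chain map $K(A\setminus I;G)\to K(A;G)$.

Now fix a set $Z\subset N$ of \emph{marked} indices, and abbreviate $K(A)=K(A;N\setminus Z)$. A \emph{system of clusters} is a family $\mathbf I=(I_z)_{z\in Z}$ of disjoint subsets of $N$ with $z\in I_z$ and $|I_z|\ge2$. We put
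\[A(\mathbf I)=N\setminus\bigcup_zI_z,\qquad\delta_{\mathbf I}=\prod_z\delta_{I_z}.\]

\begin{thm}\label{mainX}
Put $m=|Z|$ and $k=|N|-m$, and assume $2k-m\le g$.

$(1)$ The map $\sum\delta_{\mathbf I}:\bigoplus_{\mathbf I}H^{2|A(\mathbf I)|}\bigl(K(A(\mathbf I))\bigr)\to H^{2k}(K(N))$ is injective.

$(2)$ The map $\sum\delta_{\mathbf I}:\bigoplus_{\mathbf I}H^{2|A(\mathbf I)|}\bigl(K(A(\mathbf I)*)\bigr)\to H^{2k}(K(N*))$ is surjective.
\end{thm}

\subsection{Filtration by the number of distinct points}
\begin{lem}\label{koszul}
Let $G\subset N$ be nonempty, let $G\subset A\subset N*$, and put $e=|A\setminus G|$. Then $H^i(K(A;G))=0$ if $i<2|G|$ and $i\le g+e$.
\end{lem}

\begin{proof}
Let $Y_1,\ldots,Y_e$ be the curves attached to the indices in $A\setminus G$. We show that $K(A;G)$ has a finite filtration whose graded pieces are quasi-isomorphic to direct sums of complexes
\begin{equation}\label{eq:pieces}
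P_r(Y_1,\ldots,Y_e)\bigl[-2(|G|-r)\bigr],\qquad1\le r\le|G|.
\end{equation}
The lemma then follows from Theorem \ref{mainU}.

For $A'\subset A$, let $\Lambda^{(r)}(A')\subset\Lambda(A')$ consist of the forms whose pull-back to $\Delta_\rho$ vanishes for every partition $\rho$ of $G\cap A'$ into fewer than $r$ blocks. Near any point, the diagonals through it are linear subspaces in suitable coordinates, and the radial homotopy preserves vanishing on them. So the corresponding sheaves of forms are a fine resolution of the constant sheaf on the complement of these diagonals, extended by zero.

Let $\Lambda_\rho$ be the complex of compactly supported forms on $\Delta_\rho\subset X_{A'}$ that vanish on all $\Delta_{\rho'}$ with $\rho'$ strictly coarser than $\rho$. The preceding remark applies to it as well. Write $\Omega_c$ for compactly supported smooth forms, and put $B=A'\setminus G$. Then restriction and extension by zero give quasi-isomorphisms
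\begin{equation}\label{eq:zig}
\Lambda^{(r)}(A')/\Lambda^{(r+1)}(A')\longrightarrow\bigoplus_{|\rho|=r}\Lambda_\rho\longleftarrow\bigoplus_{|\rho|=r}\Omega_c(U_\rho\times Y_B),
\end{equation}
where $U_\rho$ is the configuration space indexed by the blocks of $\rho$. Indeed, all three complexes compute the compactly supported cohomology of the strata with $r$ blocks.

The complex $K(A;G)$ is dual to a complex with summands $\Lambda(A\setminus\bigcup\nu)$, whose differential is the sum of $d$ and the operators $\pm\partial_I$. Let $\nu_G$ be the set of members of $\nu$ contained in $G$. In filtration step $r$, take $\Lambda^{(r-|\nu_G|)}$ in the summand $\nu$. The operator $\partial_I$ maps $\Lambda^{(r)}$ to $\Lambda^{(r-1)}$ if $I\subset G$, and preserves $\Lambda^{(r)}$ if $I$ is a singleton outside $G$. So this is a filtration by subcomplexes.

Apply \eqref{eq:zig} to the $r$-th graded piece. Its terms are indexed by pairs $(\nu,\rho)$ for which $\rho\cup\nu_G$ is a partition of $G$ into $r$ blocks. The differential preserves this partition. It either moves one block from $\rho$ to $\nu$ or removes one index from $B$, and acts by integration over the corresponding point. The maps in \eqref{eq:zig} commute with these integrations.

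For a fixed partition of $G$, we thus obtain the total complex of the cube $\Omega_c(U_\rho\times Y_B)$, where $\rho$ runs over the subsets of the set of blocks and $B\subset[e]$. Integration along a fiber is dual to pull-back. So the dual complex is $P_r(Y_1,\ldots,Y_e)$ up to a shift. The codimension of $\Delta_\rho$ and the degrees of the $\epsilon_I$ add up to the shift in \eqref{eq:pieces}.
\end{proof}

\subsection{Proof of Theorem \ref{mainX}}
We use induction on $m$. For $m=0$ both maps are the identity. Let $m\ge1$, choose $z\in Z$, and put $G=(N\setminus Z)\cup\{z\}$. Then
\[|G|=k+1,\qquad|N\setminus G|=m-1.\]
The members of $\cF(G)$ not in $\cF(N\setminus Z)$ are the sets $I$ with $z\in I\subset G$ and $|I|\ge2$. No two of them are disjoint. Hence, for $A=N$ and for $A=N*$, there is an exact sequence of complexes
\[0\to K(A)\to K(A;G)\to\bigoplus_IK(A\setminus I)\,\epsilon_I\to0 .\]
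Its connecting map is $\sum\delta_I$ up to sign, and we get an exact sequence
\begin{multline*}
H^{2k-1}(K(A;G))\to\bigoplus_IH^{2(k-|I|+1)}(K(A\setminus I))\\
\to H^{2k}(K(A))\to H^{2k}(K(A;G)).
\end{multline*}

Note that $2k<2|G|$. For $A=N$ we have $e=m-1$ and $2k-1\le g+e$, so the first term vanishes by Lemma \ref{koszul}. For $A=N*$ we have $e=m$ and $2k\le g+e$, so the last term vanishes.

Finally, $N\setminus I$ has $m'=m-1$ marked indices and $k'=k-|I|+1$ unmarked ones, and $2k'-m'<2k-m\le g$. Applying the induction hypothesis to each $N\setminus I$ proves both assertions. \qed

\section{Computation for the case of a Jacobian}
\subsection{Statement for $J$}
\begin{thm}\label{mainJ}
Let $C$ be very general and $0\le j<k$. Then $\varphi$ is injective on $R^k_{(j)}$ if and only if $k+j\le g$.
\end{thm}

The two implications are Lemmas \ref{lower} and \ref{upper}. Before proving them we record the consequence for Polishchuk's conjecture.

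\begin{thm}\label{polish}
Let $C$ be very general and $0\le j\le k\le g$. Put $m=k-j$ and $b=g-k$. If $j\le\max(m,b)$, then $\Ker\varphi$ and $\ag$ agree in $R^k_{(j)}$, and $\dim\varphi(R^k_{(j)})$ is the number of partitions of $j$ contained in an $m\times b$ rectangle. In particular, Polishchuk's conjecture holds in every weight $j\le(g+1)/3$.
\end{thm}

\begin{proof}
By the symmetry in Section \ref{subsec:taut} we may assume $j\le b$. Then $\varphi$ is injective on $R^k_{(j)}$, by Theorem \ref{mainJ} if $m\ge1$ and trivially if $m=0$. The monomials correspond to the partitions of $j$ into at most $m$ parts, and these parts are at most $j\le b$. If $3j\le g+1$, then $\max(m,b)\ge(g-j)/2\ge j-\frac12$, so the hypothesis holds for every $k\le g$. In codimension greater than $g$ there is nothing to prove.
\end{proof}

\subsection{A lower bound of the kernel}
This part is a computation inside Polishchuk's ideal, and is valid for every curve. Put
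\[h(z)=\sum_{a\ge0}\frac{(2a)!}{a!}\,x_{a+1}z^a,\]
and let $\xi_{m,j}\in R^{m+j}_{(j)}$ be the coefficient of $z^j$ in $h(z)^m$. It is nonzero for $m\ge1$.

\begin{lem}\label{lower}
If $m\ge1$ and $m+2j>g$, then $\xi_{m,j}\in\ag$. Hence $\varphi$ is not injective on $R^k_{(j)}$ when $j<k$ and $k+j>g$.
\end{lem}

\begin{proof}
The recursion for the Catalan numbers gives
\[\sum_{a+c=n}\binom{n+2}{a+1}\frac{(2a)!}{a!}\frac{(2c)!}{c!}=2(2n+1)\frac{(2n)!}{n!}.\]
Therefore
\[\cD(h^{m+1})=-g(m+1)h^m+(m+1)m\,h^{m-1}(2zh'+h).\]
Taking the coefficient of $z^j$, we obtain
\[\cD\,\xi_{m+1,j}=(m+1)(m+2j-g)\,\xi_{m,j}.\]
For $m>g$ we have $\xi_{m,j}\in\ag$ by definition. The claim follows by descending induction on $m$.
\end{proof}

\subsection{An upper bound of the kernel}
\begin{lem}\label{upper}
If $C$ is very general, $j<k$ and $k+j\le g$, then $\varphi$ is injective on $R^k_{(j)}$.
\end{lem}

\begin{proof}
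Put $m=k-j$, so that $2k-m\le g$. Suppose that $\sum_\lambda c_\lambda p_\lambda=0$ in $\mathrm A(J)$. Here $\lambda$ runs over the partitions of $k$ into $m$ parts, and $p_\lambda=\prod p_{\lambda_i}$. Let $N$ be a set with $k+m$ elements, and choose $Z\subset N$ with $|Z|=m$.

\smallskip\noindent
\emph{Pull-back to $C^N$.} Let $\Sigma:C^N\to J$ be the sum of the Abel-Jacobi maps. Index an additional copy of $C$ by $0$, and write $o_i$ for the divisor on which the $i$-th point is $o$. By biadditivity of $\ell$,
\[\Sigma^*p_a=\frac1{(a+1)!}\,\pr_*\Bigl(\sum_{i\in N}(\Delta_{0i}-o_0-o_i)\Bigr)^{a+1}\]
in the Chow ring, where $\pr$ forgets the index $0$. We have $o_0^2=0$ and $o_0(\Delta_{0i}-o_i)=0$. So for $|I|\ge2$,
\[\Gamma_I:=\pr_*\prod_{i\in I}(\Delta_{0i}-o_0-o_i)=\sum_{\emptyset\ne I'\subset I}(-1)^{|I\setminus I'|}\,\Delta_{I'}\prod_{i\in I\setminus I'}o_i .\]

Expand $\Sigma^*p_\lambda$. Each term involves $\sum(\lambda_i+1)=|N|$ choices of an index in $N$. If an index is repeated, another one is missing, and the term is pulled back from $C^{N\setminus\{i\}}$ for some $i$. The other terms add up to
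\[|\mathrm{Aut}\,\lambda|\sum_\rho\prod_{I\in\rho}\Gamma_I .\]
Here $\rho$ runs over the partitions of $N$ with blocks of sizes $\lambda_i+1$, and $\mathrm{Aut}\,\lambda$ is the group permuting equal parts of $\lambda$.

Since $\sum c_\lambda\Sigma^*p_\lambda$ is algebraically trivial, there are a smooth projective connected curve $Y$, points $\sigma_0,\sigma_1\in Y$ and a class $\gamma\in\mathrm{CH}^k(C^N\times Y)_\Q$ such that
\begin{equation}\label{eq:rel}
\sum_\lambda c_\lambda|\mathrm{Aut}\,\lambda|\sum_\rho\prod_{I\in\rho}\Gamma_I+\sum_{i\in N}\pr_{N\setminus\{i\}}^*\eta_i=\sigma_1^*\gamma-\sigma_0^*\gamma
\end{equation}
in $\mathrm{CH}^k(C^N)_\Q$, for suitable cycles $\eta_i$.

\smallskip\noindent
\emph{Spreading out.} All these data, including the rational equivalence in \eqref{eq:rel}, are defined over a field finitely generated over $\overline\Q$. Spread them out over a smooth variety with this function field. As $C$ is very general, that variety dominates $M_g$. After extending scalars to $\C$, it has a smooth connected affine subvariety $S$ which is \'etale over the moduli stack.

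We are now in the setting of Section \ref{sec:prod}, with $Y_*\to S$ the spread of $Y$. The identity \eqref{eq:rel} holds in $H^{2k}(X_N;\C)$. Let $u\in H^{2k}(K(N))$ be the image of its two sides under \eqref{eq:toK}. We compute $u$ from each side.

\smallskip\noindent
\emph{The left side.} The pull-backs of the $\eta_i$ map to zero. Every other term is a multiple of
\[\Delta_{I'_1}\cdots\Delta_{I'_m}\prod_{i\in A}o_i,\qquad N=I'_1\sqcup\cdots\sqcup I'_m\sqcup A .\]
Such a term maps to zero if some $I'_l$ is a singleton or misses $Z$. Otherwise each of the $m$ sets contains exactly one marked index, so they form a system of clusters $\mathbf I$ with $A(\mathbf I)=A$. Hence
\[u=\sum_{\mathbf I}\delta_{\mathbf I}w_{\mathbf I},\qquad w_{\mathbf I}\in H^{2|A(\mathbf I)|}\bigl(K(A(\mathbf I))\bigr).\]
If $A(\mathbf I)=\emptyset$ and the clusters have sizes $\lambda_i+1$, only the leading term of one product $\prod\Gamma_I$ contributes. In that case
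\[w_{\mathbf I}=c_\lambda|\mathrm{Aut}\,\lambda|\in H^0(K(\emptyset))=H^0(S;\C)=\C .\]

\smallskip\noindent
\emph{The right side.} Let $\tau$ be a closed $2$-form on $Y_*$ representing $[\sigma_1(S)]-[\sigma_0(S)]$. For $A\subset N$, consider the map $\Lambda(A)\to\Lambda(A*)$ which pulls a form back and multiplies it by $\tau$. Its transpose
\[\tau_*:M(A*)\to M(A)\]
induces $\sigma_1^*-\sigma_0^*$ in cohomology, and commutes with $\delta_I$ for all $I\subset N$. The integral of $\tau$ over each fiber is zero, so $\tau_*\delta_{\{*\}}=0$ on the level of complexes. Thus $\tau_*$ extends to chain maps $K(A*)\to K(A)$, defined to be zero on the summands containing $\epsilon_{\{*\}}$. These maps still commute with the $\delta_I$.

By Theorem \ref{mainX}\,(2), the image of $\gamma$ in $H^{2k}(K(N*))$ can be written as $\sum\delta_{\mathbf I}\gamma_{\mathbf I}$. Hence
\[u=\sum_{\mathbf I}\delta_{\mathbf I}\,\tau_*\gamma_{\mathbf I}.\]
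If $A(\mathbf I)=\emptyset$, then $\gamma_{\mathbf I}$ lies in $H^0(K(\{*\}))$. The complex $K(\{*\})$ is the cone of the pull-back $M(\emptyset)\to M(\{*\})$. This map is bijective on $H^0$, and injective on $H^1$ because $Y_*\to S$ has a section. So $\gamma_{\mathbf I}=0$.

\smallskip
By Theorem \ref{mainX}\,(1), $w_{\mathbf I}=\tau_*\gamma_{\mathbf I}$ for every $\mathbf I$. For each $\lambda$ there is a system of clusters with sizes $\lambda_i+1$, and it has $A(\mathbf I)=\emptyset$. Therefore $c_\lambda=0$.
\end{proof}

This completes the proof of Theorem \ref{mainJ}.

\section{The cases of $g\le8$}\label{sec:low}
\begin{thm}
Let $C$ be very general. If $g\le7$, then $\Ker\varphi=\ag$. If $g=8$, then $\Ker\varphi$ and $\ag$ agree outside $R^6_{(4)}$.
\end{thm}

\begin{proof}
By the symmetry in Section \ref{subsec:taut} and Theorem \ref{polish}, we need only consider $1\le m\le b<j$. If $m=1$, then $R^k_{(j)}$ is spanned by $\xi_{1,j}$, which lies in $\ag$ by Lemma \ref{lower}. If $m\ge2$, then $g=m+b+j\le8$ leaves only $(m,b,j)=(2,2,3)$ with $g=7$, and $(2,2,4)$ with $g=8$. The latter is the excluded bidegree.

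Let $g=7$. The space $R^5_{(3)}$ has basis $x_1x_4,\ x_2x_3$, and $\ag$ contains
\[\xi_{2,3}=48\,(5x_1x_4+x_2x_3).\]
So it suffices to show that $p_1p_4\ne0$. We have $p_4\ne0$ by Theorem \ref{mainJ}, and $p_4$ has $\mathfrak{sl}_2$-weight $m-b=-2$. In a finite dimensional $\mathfrak{sl}_2$-module the raising operator is injective on negative weights. Hence $p_1p_4\neq0$.
\end{proof}

\end{document}
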